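\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bCP}{\mathbb{CP}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\on}{\operatorname}
\newcommand{\geom}{{\on{geom}}}
\newcommand{\id}{\on{id}}
\newcommand{\qu}{/\kern-.7ex/}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}
\newcommand{\tri}{\null\hfill$\triangle$}
\newcommand{\step}[2]{\medskip\noindent{\sc Step #1:} {\it #2}\medskip\par\noindent}

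\begin{document}

\title{A Barr--Beck theorem for Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L \subset M^-\times Q$ be a monotone Lagrangian correspondence whose projection to $Q$ has local sections.
We prove that the Fukaya category of $Q$, taken over the Novikov ring and completed, is the category of modules over a monad on the Fukaya category of $M$.
In particular, this describes the Fukaya category of a monotone symplectic quotient $M\qu G$ for every compact connected group $G$.
It applies even to $M=\bC^n$, whose Fukaya category vanishes over the Novikov field.
We work with extended Fukaya categories and with coefficients mod 2.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{b:realization}, Bottman compactified the spaces of \textbf{witch curves}, which are configurations of marked vertical lines in the plane.
These spaces are meant to index the operations of the symplectic $(A_\infty,2)$-category \textsf{Symp}, a structure that would record all the functors between Fukaya categories induced by Lagrangian correspondences \cite{ab,bw}.
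One wants these functors in order to compute one Fukaya category from another.
The test case is symplectic reduction: a level set of a moment map is a correspondence from $M$ to $M\qu G$, and one would like to recover the Fukaya category of $M\qu G$ from that of $M$ and this correspondence.
Bottman has named a Barr--Beck theorem for the Fukaya category as a goal of his work with Abouzaid \cite{b:talk}.

We prove such a theorem in the monotone setting.
Its hypothesis turns out to be elementary, provided that one keeps track of energy.

Fix $\tau>0$.
Denote by $\Lambda_0=\{\sum_i q^{\lambda_i} \mid \lambda_i\geq0,\ \lambda_i\to\infty\}$ the Novikov ring over $\bZ/2$, and by $\Lambda$ its field of fractions.
All complexes are ungraded.
A \textbf{manifold} will mean a connected symplectic manifold that is closed or equal to $\bC^n$, and that has $\omega=2\tau c_1$ on $\pi_2$.
A \textbf{correspondence} from $M$ to $N$ is a closed, connected, orientable Lagrangian $L\subset M^-\times N$ with $\omega=\tau\mu$ on $\pi_2(M^-\times N,L)$, where $\mu$ is the Maslov index.
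Its transpose is denoted $L^t$.
A \textbf{sequence} is a nonempty composable string of correspondences, and $KL$ denotes $K$ followed by $L$.

For manifolds $P$ and $Y$, the sequences from $P$ to $Y$ are the objects of a $\Lambda_0$-linear dg category $\cF(P,Y)$ of quilted Floer cochains.
Inverting $q$ gives the extended Fukaya category of \cite{ww:func,mww}, and the case $P=\on{pt}$ is the extended Fukaya category of $Y$.
We denote by $\cD(P,Y)$ the \textbf{completed derived category}: the $\infty$-category of modules over $\cF(P,Y)$, modulo those whose reduction mod $q$ has cohomology killed by every positive power of $q$.
A sequence defines an object of $\cD(P,Y)$ via the Yoneda embedding.

We say that $L\subset M^-\times Q$ \textbf{covers} $Q$ if every point of $Q$ is the image of a point at which the projection $L\to Q$ is a submersion.
Here is our main result.

\begin{theorem}
\label{thm:main}
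Suppose that a correspondence $L$ from $M$ to $Q$ covers $Q$, and fix a manifold $P$.
Denote by $L^*\colon\cD(P,Q)\to\cD(P,M)$ the restriction along $A\mapsto AL$, by $L_!$ its left adjoint, and by $\sA\coloneqq L^*L_!$ the resulting monad.
\begin{itemize}
\item[] {\sc(monadic)} $L^*$ induces an equivalence $\cD(P,Q)\simeq\on{Mod}_\sA\bigl(\cD(P,M)\bigr)$.
\item[] {\sc(geometric)} $L^*$ sends a sequence $K$ to $KL^t$. The monad $\sA$ preserves colimits and sends a sequence $A$ to $ALL^t$.
\item[] {\sc(reconstruction)} For all sequences $K,K'$ from $P$ to $Q$, the quilted Floer cohomology is
\[
HF(K,K';\Lambda)\cong H\on{Hom}_\sA(KL^t,K'L^t)\otimes_{\Lambda_0}\Lambda.
\]
\end{itemize}
\end{theorem}

\begin{corollary}
\label{cor:quotient}
Suppose that a compact connected Lie group $G$ acts on a manifold $M$ with proper moment map $\Phi$, that it acts freely on $Z\coloneqq\Phi^{-1}(0)\neq\emptyset$, and that the equivariant symplectic class equals $2\tau c_1^G(TM)$.
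Then $\cD(P,M\qu G)$ is the category of modules over the monad $A\mapsto AZZ^t$ on $\cD(P,M)$.
\end{corollary}

\noindent
The geometric composition of $ZZ^t$ is the Lagrangian $\{(x,gx)\mid x\in Z,\ g\in G\}\subset M^-\times M$, so this monad can be thought of as averaging over $G$.
The corollary applies, for instance, to Grassmannians and to toric Fano manifolds, viewed as quotients of $\bC^n$.
Thm.~\ref{thm:main} also applies to every monotone fibered coisotropic, and it does not require $L\to Q$ to be a fibration.
Neither result assumes that any Fukaya category is smooth, is generated by given objects, or computes quantum cohomology.

Functors from correspondences were constructed on cohomology by Wehrheim--Woodward \cite{ww:func}, on chains by Ma'u--Wehrheim--Woodward \cite{mww}, and without monotonicity by Fukaya \cite{fukaya}.
These works do not say when such a functor determines its source.
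For quotients, the expected relation between the two Fukaya categories goes back to Teleman \cite{teleman}.
Pomerleano--Teleman \cite{pt} treat its analogue for the quantum cohomology of closed monotone manifolds, Evans--Lekili \cite{el} study the case in which $M\qu G$ is a point, and Choa--Hu--Lau--Li \cite{chll} study reductions of Liouville sectors.
For sphere bundles, the sequence $L^tL$ is the subject of Perutz's Gysin sequence \cite{perutz}.
We know of no earlier monadicity theorem for a general class of correspondences between closed manifolds.

The main point is to show that $L^*$ is conservative.
We do not attempt to compute $L^tL$.
Instead we show that a local section of $L\to Q$ splits the map $K\to KL^tL$ over one ball and at low energy.
It follows that a module killed by $L^*$ cannot detect a small Hamiltonian supported in that ball.
Finitely many such Hamiltonians add up to a positive constant, and this forces the module to vanish.
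Deducing descent from nilpotence is an idea from \cite{mathew}, and the covering argument is that of Lusternik--Schnirelmann.
The principle that torsion objects over $\Lambda_0$ can determine non-torsion ones comes from Tamarkin \cite{tamarkin}.
For filtered Fukaya categories in general, see \cite{bcz}.

We should be clear about what is not proven.
We do not treat non-monotone manifolds, signs, or gradings.
We do not identify $\sA$-modules with $G$-equivariant objects, so Cor.~\ref{cor:quotient} does not settle Teleman's conjecture.
Finally, we need only a part of \textsf{Symp}, and we build it without counting witch balls: our seams reach infinity in cylindrical ends, so no strip ever shrinks.

\subsection{An example of descent}
\label{ss:example}

Let $S^1$ act diagonally on $M=\bC^n$ for $n\geq2$, so that $Z$ is a sphere and $Q=\bCP^{n-1}$.
Every compact subset of $\bC^n$ is displaceable, so every object of $\cF(\on{pt},\bC^n)$ becomes zero when $q$ is inverted.
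On the other hand, the Clifford torus in $\bCP^{n-1}$ has nonzero Floer cohomology \cite{cho}.
Thus Thm.~\ref{thm:main} would be false over $\Lambda$.

The Gysin sequence suggests why it is true over $\Lambda_0$.
One expects $Z^tZ$ to be the cone of the hyperplane class $x$ acting on the diagonal of $\bCP^{n-1}$, so that $Z^*$ kills exactly the modules on which $x$ is invertible.
In quantum cohomology we have $x^n=q^{2\tau n}$.
Over $\Lambda$, the class $x$ is therefore invertible on every module.
Modulo $q$ it is nilpotent, so it is invertible only on the zero module.
Lemma~\ref{lem:split} supplies this nilpotence for an arbitrary cover, where no Gysin sequence is available.

\section{Descent along a Lagrangian correspondence}

This section contains the proof of Thm.~\ref{thm:main}.
In \S\ref{ss:quilts} we set up quilted Floer complexes, and in \S\ref{ss:families} we construct families of quilts with controlled curvature.
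We use these families in \S\ref{ss:filtered} to define $\cF(P,Y)$.
The geometric heart of the paper is \S\ref{ss:split}, and we complete the proof in \S\ref{ss:completed}.

\subsection{Quilted surfaces and Floer complexes}
\label{ss:quilts}

A nonconstant holomorphic sphere, or a nonconstant holomorphic disk with boundary on a correspondence, has Maslov index at least 2 and area at least $2\tau$.
Denote by $w(L)\in\bZ/2$ the number of Maslov index 2 disks through a generic point of $L$, and extend $w$ additively to sequences.
Note that $w(L^t)=w(L)$.
A \textbf{pair} $(K,K')$ consists of two sequences with the same source, the same target, and $w(K)=w(K')$.

\begin{definition}
A \textbf{diagram} is a nonempty finite graph in $\bR\times[0,1]$ whose edges, called \textbf{strings}, are transverse to all horizontal lines.
Each string starts on $\bR\times\{0\}$ or at a vertex, and stops on $\bR\times\{1\}$ or at a vertex.
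Each vertex has at least one string below it and at least one above it.
The regions are labeled by manifolds, and each string by a correspondence from the label on its left to the label on its right.
We identify diagrams that are isotopic through diagrams.
The vertices are the \textbf{inputs}, and we require the strings below and above each input to form a pair.
The pair read along $\bR\times\{0\}$ and $\bR\times\{1\}$ is the \textbf{output}.
\tri
\end{definition}

\noindent
For example, a smooth witch curve with labeled seams determines a diagram.
One diagram can be substituted into an input of another, and substitution is associative.
We name four kinds of diagrams.
The \textbf{identity} has one vertex, which meets all of its strings.
The \textbf{unit} has no vertices.
The \textbf{product} stacks two identity diagrams.
\textbf{Whiskering} by $L$ adds a string labeled $L$ to the right of an identity diagram.

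Collapsing the boundary and the two ends of $\bR\times[0,1]$ to a point turns a diagram into a connected graph on $S^2$.
In particular, every region is a disk, and a diagram has no automorphisms.

\begin{definition}
A \textbf{quilted surface} is a punctured sphere with one puncture distinguished as the output, and with finitely many disjoint properly embedded curves, called \textbf{seams}.
The complementary \textbf{patches} and the seams are labeled as above.
The surface is equipped with:
\begin{itemize}
\item an \textbf{end} at each puncture, i.e.\ coordinates $(s,t)\in\bR^\pm\times\bR/m\bZ$ in which the seams are the lines $t\in\bZ$, with the minus sign at the output;
\item disjoint tubular neighborhoods $\sigma\times[-\frac14,\frac14]$ of the seams $\sigma$, called \textbf{bands}, which are standard on the ends;
\item a complex structure that is standard on the ends, and for which the reflection of each band is antiholomorphic.
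\end{itemize}
If a seam is labeled by $L\subset M^-\times N$, then a map $u$ from the patches to their labels \textbf{folds} to a map $U\colon\sigma\times[0,\frac14]\to M^-\times N$.

\textbf{Perturbation data} consist of a Hamiltonian-valued 1-form $\sH$ on each patch that vanishes on the bands, and a domain-dependent compatible almost complex structure $J$.
On a folded band, $J$ is a structure on $M^-\times N$, which need only be split for $t\geq\frac18$.
Outside a compact subset of the target, we require that $\sH$ vanish and that $J$ be split and standard on each factor $\bC^n$.
A \textbf{solution} is a finite-energy map $u$ with $(du-X_\sH)^{0,1}=0$ whose folded maps send each seam into its label.
\tri
\end{definition}

\begin{definition}
A \textbf{Floer datum} $\sff$ for a pair consists of $s$-independent perturbation data $(H\,dt,J)$ on the corresponding quilted cylinder, together with a number
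\[
a(\sff)>\|H\|\coloneqq\int_{\bR/m\bZ}\max|H_t|\,dt.
\]
Fix a nondecreasing function $\chi\colon[0,\infty)\to[0,1]$ that vanishes near 0 and equals 1 on $[1,\infty)$.
When the ends of a quilted surface carry Floer data, we require its perturbation data to equal $(\chi(|s|)H\,dt,J)$ on each end.
We denote by $\sH^\circ$ the part of $\sH$ away from the ends.
\tri
\end{definition}

The topological energy $E(u)\coloneqq\int u^*\omega-d(u^*\sH)$ is locally constant in families with fixed limits.
It differs from the geometric energy $E_\geom(u)\coloneqq\frac12\int|du-X_\sH|^2$ by the integral of the curvature of $\sH$ along $u$ (see \S8g of \cite{seidel}).
Therefore
\begin{align}
\label{eq:energy}
|E(u)-E_\geom(u)|\leq\kappa(\sH)\coloneqq\int\Bigl(\max|d\sH|+\tfrac12\max|\{\sH,\sH\}|\Bigr),
\end{align}
where $d$ is taken in the domain and the maxima are taken over the target.
Each end contributes $\|H\|$ to $\kappa$.
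Multiplying $\sH^\circ$ by a number in $[0,1]$ does not increase $\kappa$.

After folding, the equation is locally a Cauchy--Riemann equation with Lagrangian boundary conditions, and the maximum principle controls the factors $\bC^n$.
We use the following standard facts about solutions with nondegenerate limits, over families of domains \cite{seidel,ww:quilts,mau,mww}.
The linearized operators are Fredholm.
A sequence with bounded energy has a subsequence converging to a broken solution with sphere and disk bubbles, and the index and $E$ are additive over the components of the limit.
A once-broken solution with regular, rigid components is the limit of exactly one end of the corresponding one-dimensional moduli space.

Define $CF(\sff)$ to be the $\Lambda$-vector space spanned by the stationary solutions on the cylinder.
Its differential $d$ counts trajectories of index 1, with weights $q^{E(u)}$.
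The \textbf{valuation} $\nu(x)$ of an element is the smallest exponent of $q$ that occurs in it.
We say that a map $f$ \textbf{loses} $a$ if $\nu(f(x))\geq\nu(x)-a$ for all $x$.
The differential loses nothing.
We call $\sff$ \textbf{regular} if the stationary solutions are nondegenerate, all trajectories are regular, and $d^2=0$.

\begin{lemma}
\label{lem:floer}
Every pair has regular Floer data with $a(\sff)$ arbitrarily small and with $(H,J)$ arbitrarily $C^\infty$-close to $(0,J_0)$, for any given split $J_0$.
\end{lemma}

\begin{proof}
The endpoints of the Hamiltonian chords in the various strips depend submersively on their initial points and on $H$.
By Sard's theorem, a generic $H$ is nondegenerate.

Next, let $u$ be a trajectory.
Suppose that $\xi$ annihilates the image of the linearized operator and all variations of $J$ supported in the parts $0<t<\frac18$ of the folded bands.
For each seam $\sigma$, denote by $N_\sigma$ the union of the two adjacent strips, with the points within $\frac18$ of the neighboring seams removed.
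These sets cover the cylinder.
If the folded map at $\sigma$ depends on $s$, then its regular points in the sense of Thm.~4.3 of \cite{fhs} are dense, because the proof of that theorem is local in $t$.
As in \cite{fhs}, $\xi$ then vanishes on an open subset of the folded band, hence on $N_\sigma$ by unique continuation.
If the folded map does not depend on $s$, then by unique continuation $u$ agrees on $N_\sigma$ with its stationary limit.
Thus $\xi$ lies in the cokernel of the operator at a stationary solution, and so $\xi=0$.
By the Sard--Smale theorem, a generic $J$ is regular.

For generic $J$, Oh's argument \cite{oh} gives $d^2=(w(K)+w(K'))q^{2\tau}=0$.
\end{proof}

\subsection{Consistent families of quilts}
\label{ss:families}

We organize our families by trees with edge lengths, following Boardman--Vogt \cite{bv}.
Cubical families of Floer data are used in a similar way in \cite{agv}.

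\begin{definition}
A \textbf{tree} $T$ is a rooted tree with at least one vertex, whose vertices are labeled by diagrams.
The inputs of the diagram at a vertex correspond to the leaves and incoming edges at that vertex.
The diagram at the upper end of an edge must have the matching output.
Each leaf and each edge carries a regular Floer datum.
Set
\[
CF(T)\coloneqq\bigotimes_{\text{leaves}}CF(\sff),
\qquad
\rho(T)\coloneqq\sum_{\text{leaves}}a(\sff)+2\sum_{\text{edges}}a(\sff).
\]
Performing all the substitutions gives a diagram $|T|$, whose output we call the output of $T$.
For an edge $e$ with Floer datum $\sff_e$, denote by $T/e$ the result of performing the substitution at $e$.
Denote by $T^e$ the part of $T$ above $e$, and by $T_e$ the part below it, in which $e$ has become a leaf.
\tri
\end{definition}

\noindent
Note that $\rho(T/e)<\rho(T)$ and $\rho(T)=\rho(T_e)+\rho(T^e)+a(\sff_e)$.
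Denote by $\square_T$ the product of copies of $[0,\infty)$ with coordinates $\ell_e$ indexed by the edges.
We compactify it to a cube $\ol\square_T$, using $\exp(-\ell_e)$ as a coordinate near $\ell_e=\infty$.

\begin{lemma}
\label{lem:families}
For every tree $T$ and every regular Floer datum $\sff$ for its output, we can choose a smooth family $S_{T,\sff}\to\square_T$ of quilted surfaces of type $|T|$ with perturbation data, so that the following hold.
\begin{itemize}
\item[] {\sc(collar)} Near $\ell_e=0$, the family is pulled back from $S_{T/e,\sff}$.
\item[] {\sc(neck)} For large $\ell_e$, the surfaces and $J$ are obtained by gluing $S_{T^e,\sff_e}$ to $S_{T_e,\sff}$ along a neck $0\leq s\leq\ell_e$.
On the neck we have $\sH=\chi(s)\chi(\ell_e-s)H\,dt$.
Away from the neck, $\sH$ extends smoothly to $\ell_e=\infty$, where it equals the data of the two halves.
\item[] {\sc(curvature)} $\kappa(\sH)<\rho(T)+a(\sff)$ on all of $\ol\square_T$.
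\item[] {\sc(regular)} Every solution is regular for the parametrized problem.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by induction on the number of edges.

\step{1}{If we forget complex structures, then any smooth family of quilted surfaces of type $|T|$ is trivial.}
On each seam, choose a fiberwise density that equals $|ds|$ on the ends and gives the rest of the seam length 1.
These conditions are convex, so such densities exist.
This trivializes the seams, and hence the union of the ends and the bands.
The rest of each patch is a disk.
The trivialization extends over it because $\on{Diff}(D^2,\partial)$ is contractible \cite{smale}.

\step{2}{We construct the surfaces and $J$.}
{\sc(Collar)} and {\sc(neck)} prescribe them wherever some $\ell_e$ is very small or very large.
Two such prescriptions agree on their overlap, by induction and because gluings at different edges commute.
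The identifications satisfy the cocycle condition, because a biholomorphism that is the identity on an end is the identity.
By Step 1, the underlying smooth family extends over $\square_T$.
Extend the complex structures by interpolating between Riemannian metrics that are standard on the ends and invariant under the reflections of the bands.
Extend $J$ by interpolating between metrics on the targets and applying the polar decomposition, which preserves splittings.

\step{3}{We construct $\sH$.}
If $T$ has no edges, set $\sH^\circ=0$.
Otherwise, {\sc(collar)} and {\sc(neck)} are affine conditions on $\sH$, so we can satisfy them locally near $\partial\ol\square_T$ and then use a partition of unity.
Near a face $\ell_e=0$ the data are already prescribed.
Near a corner at infinity, the data on the faces agree on their intersections, and so they extend by inclusion--exclusion, as in Lemma~9.5 of \cite{seidel}.
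On the face $\ell_e=\infty$ we have
\[
\kappa<\rho(T_e)+a(\sff)+\rho(T^e)+a(\sff_e)=\rho(T)+a(\sff),
\]
and the same bound holds on the face $\ell_e=0$.
It therefore holds on a neighborhood of $\partial\ol\square_T$.
Multiply $\sH^\circ$ by a cutoff function on $\ol\square_T$ that is supported in this neighborhood and equals 1 near the boundary.
Now {\sc(curvature)} holds everywhere.

\step{4}{We achieve regularity.}
In the collars, regularity holds by induction.
Elsewhere, add to $\sH$ a small perturbation that is supported away from the ends, the long necks, and the bands, and that vanishes to infinite order at $\ell_e=\infty$.
Such a perturbation can be arbitrary on an open subset of each patch.
An element of the cokernel of the universal linearized operator vanishes on these subsets.
By unique continuation it vanishes on the split part of each patch, and then on each folded band.
The Sard--Smale theorem completes the proof.
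\end{proof}

Define $m_{T,\sff}\colon CF(T)\to CF(\sff)$ by counting rigid solutions over $\square_T$ with weights $q^{E(u)}$.

\begin{lemma}
\label{lem:master}
The map $m_{T,\sff}$ is well-defined, loses $\rho(T)+a(\sff)$, and satisfies
\begin{align}
\label{eq:master}
d\,m_{T,\sff}+m_{T,\sff}\,d=\sum_e\bigl(m_{T/e,\sff}+m_{T_e,\sff}\circ_e m_{T^e,\sff_e}\bigr).
\end{align}
\end{lemma}

\begin{proof}
Consider a sequence of solutions with bounded energy, in a moduli space of dimension $k\leq1$.
Suppose that its limit has $j$ edges of infinite length, $j'$ nonstationary trajectories, and $j''$ nonconstant bubbles.
By {\sc(regular)}, each of the $j+1$ principal components lies in a moduli space of nonnegative dimension.
Each nonstationary trajectory has index at least 1, and each bubble has index at least 2.
Additivity of the index gives $k\geq j+j'+2j''$.

For $k=0$, there are therefore finitely many solutions below each energy level.
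The bound on the loss follows from \eqref{eq:energy} and {\sc(curvature)}.
For $k=1$, the moduli space has boundary points at $\ell_e=0$, ends at which one trajectory breaks off, and ends at which one $\ell_e$ tends to infinity.
By {\sc(collar)}, {\sc(neck)}, and gluing, these are counted by the terms of \eqref{eq:master}.
\end{proof}

\begin{remark}
\label{rmk:single}
The same arguments apply to a quilted surface that does not come from a diagram.
Regular data define a chain map, a path of data defines a chain homotopy, and gluing surfaces corresponds to composition up to homotopy.
Each of these maps loses the supremum of $\kappa$ over the data involved.
We can join two sets of data without increasing this supremum, by first scaling $\sH^\circ$ to zero.
\tri
\end{remark}

\subsection{The definition of \texorpdfstring{$\cF(P,Y)$}{F(P,Y)}}
\label{ss:filtered}

Every operation on Floer complexes may lose a little energy.
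We remove these losses, and make composition strictly associative, by a weighted form of the bar construction (compare \cite{bv,agv}).

\begin{definition}
For a pair $(K,K')$, set $R(K,K')\coloneqq\bigoplus_TCF(T)$, where $T$ ranges over the trees with output $(K,K')$.
Denote an element of a summand by $(T;x)$.
Define
\begin{gather*}
\nu(T;x)\coloneqq\nu(x)-\rho(T),
\\
D(T;x)\coloneqq(T;dx)+\sum_e\Bigl((T/e;x)+(T_e;m_{T^e,\sff_e}x)\Bigr),
\end{gather*}
where $m_{T^e,\sff_e}$ acts on the factors of $x$ above $e$.
The valuation of a sum over distinct trees is the minimum of the valuations of its terms.
A diagram $F$ acts on elements $(T_1;x_1),\ldots,(T_k;x_k)$, one for each of its inputs, by substituting the root labels of the $T_i$ into $F$.
This merges the $T_i$ into one tree and tensors the $x_i$ together.
If $w(K)\neq w(K')$, set $R(K,K')\coloneqq0$.
\tri
\end{definition}

\noindent
We write $yy'$ for the action of the product diagram on $y\in R(K',K'')$ and $y'\in R(K,K')$.
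We write $1$ for the element given by the unit diagram.
From now on, $O(\delta)$ denotes a quantity bounded by a constant times $\delta$, where the constant does not depend on the Floer data.

\begin{lemma}
\label{lem:R}
The complexes $R(K,K')$ have the following properties.
\begin{itemize}
\item[] {\sc(strict)} $D^2=0$. Diagrams act by chain maps, compatibly with substitution. Neither $D$ nor the action of a diagram loses anything.
\item[] {\sc(comparison)} If $a(\sff)\leq\delta$, then there are homotopy inverse chain maps $\iota\colon CF(\sff)\to R(K,K')$ and $\pi\colon R(K,K')\to CF(\sff)$. These maps and both homotopies lose $O(\delta)$.
\item[] {\sc(product)} Suppose that $m$ is defined by regular data on a product quilt, with $\kappa$ and all $a(\sff)$ of size $O(\delta)$. Then there is a bilinear map $n$ that loses $O(\delta)$ and satisfies
\[
\iota x\,\iota x'=\iota m(x,x')+Dn(x,x')+n(dx,x')+n(x,dx').
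\]
The analogous statement holds for every other diagram.
\end{itemize}
\end{lemma}

\begin{proof}
In $D^2(T;x)$, terms that contract two edges cancel in pairs, as do terms that contract an edge and apply $d$.
So do terms that involve two edges, neither of which lies above an edge at which we evaluate.
The remaining terms are those in which we evaluate at some edge $e$ and perform the other operation on $T^e$ or on its output.
For each $e$, these sum to zero by \eqref{eq:master} for $T^e$.
Contraction decreases $\rho$.
Evaluation at $e$ loses $\rho(T^e)+a(\sff_e)$ and decreases $\rho$ by the same amount.
The claims about diagrams hold because substitution is associative and $\rho$ is additive.

Define $\iota x$ by placing $x$ on the single leaf of the identity diagram, and set $\pi(T;x)\coloneqq m_{T,\sff}(x)$.
Both lose $a(\sff)$, and $\pi$ is a chain map by \eqref{eq:master}.
Define $\theta(T;x)$ by attaching a new root below $T$, labeled by the identity diagram, along an edge that carries $\sff$.
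Then $\theta$ loses $2a(\sff)$.
The two terms of $D$ at the new edge give
\begin{align}
\label{eq:theta}
D\theta+\theta D=\id+\iota\pi.
\end{align}
The map $\pi\iota$ counts solutions on the quilted cylinder.
We can deform its data to the translation-invariant data of $\sff$ while keeping $\kappa\leq2a(\sff)$.
For the latter data the rigid solutions are stationary, so $\pi\iota$ is homotopic to the identity as claimed.

For {\sc(product)}, apply \eqref{eq:theta} to $\iota x\,\iota x'$.
The resulting term $\pi(\iota x\,\iota x')$ counts solutions on a product quilt, and Rmk.~\ref{rmk:single} compares it with $m(x,x')$.
The same proof works for any diagram.
\end{proof}

\begin{definition}
The dg category $\cF(P,Y)$ has as objects the sequences from $P$ to $Y$, and as morphism complexes the $\Lambda_0$-modules $R^{\geq0}(K,K')\coloneqq\{y\in R(K,K')\mid\nu(y)\geq0\}$.
For a correspondence $L$ from $M$ to $Q$, whiskering defines a dg functor $\cF(P,M)\to\cF(P,Q)$, $A\mapsto AL$.
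\tri
\end{definition}

\begin{remark}
Choose one Floer datum for each pair, and set $\mu^1\coloneqq d$.
For $k\geq2$, set $\mu^k\coloneqq\sum_Tm_{T,\sff}$, where $T$ ranges over the trees with $k$ leaves whose vertices are product diagrams.
The cubes $\ol\square_T$ form the cubical subdivision of the associahedron, so the $\mu^k$ count the quilted polygons that define the extended Fukaya category \cite{mww}.
By \eqref{eq:theta}, the maps $\iota$ and $x\mapsto\sum_T\theta(T;x)$ form an $A_\infty$-quasi-isomorphism from this category to $\cF(P,Y)\otimes\Lambda$.

The filtration does not depend on our choice of families.
Given two choices, allow two copies of each Floer datum, and extend the families to mixed trees by Lemma~\ref{lem:families}.
Both versions of $\cF(P,Y)$ embed in the resulting category.
These embeddings commute with $\iota$, so the cohomology of their cones on morphism complexes is killed by every positive power of $q$.
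\tri
\end{remark}

\subsection{Covers split locally}
\label{ss:split}

Fix a correspondence $L$ from $M$ to $Q$ that covers $Q$.
Then $Q$ is closed.
Set $B\coloneqq L^tL$, which is a sequence from $Q$ to itself.

The following lemma produces a chain of morphisms $c_i$.
Each has a right inverse modulo morphisms that factor through $K_{i-1}B$, and yet their product is divisible by a positive power of $q$.

\begin{lemma}
\label{lem:split}
Fix a sequence $K$ from $P$ to $Q$.
There is an $N\geq1$ such that for all sufficiently small $h>0$ and all $\delta>0$, there are sequences $K=K_0,K_1,\ldots,K_N$ and elements
\[
c_i\in R(K_i,K_{i-1}),\quad
\eta_i\in R(K_{i-1},K_{i-1}B),\quad
\beta_i\in R(K_{i-1}B,K_i),\quad
z_i\in R(K_{i-1},K_i)
\]
of valuation at least $-\delta$, of which $c_i,\eta_i,\beta_i$ are cycles, with the following properties.
\begin{itemize}
\item[] {\sc(splitting)} There are $b_i,y_i$ of valuation at least $-2h$ such that
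\[
Dz_i=\beta_i\eta_i,\qquad Db_i=c_i\beta_i,\qquad c_iz_i=1+b_i\eta_i+Dy_i.
\]
\item[] {\sc(divisible)} $c_1\cdots c_N=p+Dy$, where $\nu(p)\geq\frac h2-\delta$ and $\nu(y)\geq-2h$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to consider $\delta$ much smaller than $h$, and to prove the bounds with $O(\delta)$ in place of $\delta$.

\step{1}{We choose local models for $L$, and define the $K_i$.}
Consider a point at which $L\to Q$ is a submersion.
If $(0,v)$ is tangent to $L$ there, then $v$ is symplectically orthogonal to all of $TQ$, so $v=0$.
Thus near this point $L$ embeds in $M$.
Its image is coisotropic, and the restriction of $\omega_M$ to it is the pullback of $\omega_Q$.
By the coisotropic neighborhood theorem \cite{gotay}, there are open sets $U\subset Q$ and $0\in V\subset\bC^k$ and a symplectic embedding $U\times V\subset M$ such that
\begin{align}
\label{eq:model}
L\cap\bigl((U\times V)\times U\bigr)=\{((x,v),x)\mid x\in U,\ v\in V\cap\bR^k\}.
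\end{align}
Define a section $\sigma\colon U\to L$ by $\sigma(x)\coloneqq((x,0),x)$.

Choose finitely many such charts $(U_i,V_i,\sigma_i)$, $1\leq i\leq N$, and compact domains $C_i\subset U_i$ with smooth boundary whose interiors cover $Q$.
Choose a partition of unity $(\gamma_i)$ with $\gamma_i$ supported in the interior of $C_i$, and set $g_i\coloneqq h\gamma_i$.
Fix a compatible $J_0$ on each manifold that occurs in $K$.
When working in the $i$-th chart, we use on the middle manifold of $B$ a structure $J_0$ that equals $J_0^Q\oplus\sqrt{-1}$ on $U_i\times V_i$.
This can be arranged by shrinking the charts.

Denote by $\phi_i^\lambda$ the Hamiltonian flow of $\pm g_i$, with a sign that we will fix in Step 2.
Define $K_i$ by applying $\phi_i^1$ to the $Q$-factor of the last correspondence in $K_{i-1}$.

\step{2}{We introduce moving seam conditions, and show that solutions of low energy are local.}
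We will let the label of the last seam of $K_{i-1}$ move along a compact segment, via $\phi_i^{\psi(s)}$, where $\psi$ increases from 0 to 1.
For such moving conditions (see \cite{oh:book}), the locally constant energy $E(u)$ includes a term $\pm\int\psi'(s)g_i(u(s))\,ds$.
Here $u$ denotes the component in $Q$, and the sign depends on the direction of motion.
Thus \eqref{eq:energy} gives
\begin{align}
\label{eq:moving}
E(u)\geq E_\geom(u)\pm\int\psi'(s)g_i(u(s))\,ds-\kappa.
\end{align}
We choose the direction of the flow so that the sign is $+$ when the seam moves from the source $K_i$ to the target $K_{i-1}$.
The sign is then $-$ for the opposite motion.
We call this integral the \textbf{$g$-term}; it lies in $[0,h]$.

Below we use finitely many quilted surfaces, all of which are fixed before $h$ is chosen, and surfaces glued from them.
All Floer data and perturbation data will be $C^\infty$-close to $(0,J_0)$, with $a(\sff)$ and $\kappa$ of size $O(\delta)$.
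Lemma~\ref{lem:floer} allows this.
We claim:
\begin{itemize}
\item[] ({\sc local}) Fix $r>0$ and a compact connected subset $\Sigma$ of a closed patch of one of these surfaces.
There is an $\eps_0\in(0,2\tau)$ such that if $h$, the distance from the data to $(0,J_0)$, and $E_\geom(u)$ are less than $\eps_0$, then $u(\Sigma)$ has diameter less than $r$.
\end{itemize}
Otherwise there would be a sequence of counterexamples in which these three quantities tend to zero.
No bubbles can form, so a subsequence would converge near $\Sigma$ to a map of zero energy, which is constant.
This argument involves only a neighborhood of $\Sigma$, so $\eps_0$ does not depend on what is glued to the rest of the surface.

We choose $r$ to be smaller than the distance from $\on{supp}\gamma_i$ to $\ol{Q\setminus C_i}$, and smaller than the distances from $C_i$ and $C_i\times\{0\}$ to the complements of $U_i$ and $U_i\times V_i$.
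We also require each $\gamma_i$ to vary by less than $\frac1{2N}$ on sets of diameter $r$.
We then take $h<\eps_0/2$.
By \eqref{eq:moving}, a solution with $E<0$ and a single moving segment has $E_\geom<\eps_0$.
Such solutions satisfy {\sc(local)}, and they cannot bubble.

\step{3}{We define three Floer cochains.}
We drop the index $i$ until Step 6, and write $K,K'$ for $K_{i-1},K_i$.
On a unit quilt whose last seam moves from $K'$ to $K$, the rigid solutions define a cycle $\bar c$ for the pair $(K',K)$.
By \eqref{eq:moving}, $\nu(\bar c)\geq-O(\delta)$.

Next, add to a unit quilt for $K$ one more seam, labeled $L$.
This seam starts and stops at the output, and it cuts a disk labeled $M$ out of the last patch.
We can regard the output as the pair $(K,KB)$, in which case we denote the surface by $S_\cup$.
Its rigid solutions define a cycle $\bar\eta$ with $\nu(\bar\eta)\geq-O(\delta)$.

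We can also regard the output as $(KB,K)$.
In this case, let the last seam of $K$ move from $K$ to $K'$, mark a point $\zeta$ on the extra seam, and denote the result by $S_\cap$.
Define a cochain $\bar b$ for the pair $(KB,K')$ by counting the rigid solutions on $S_\cap$ that satisfy
\[
u(\zeta)\in\sigma(C),\qquad E(u)<0.
\]
This is a constraint of Piunikhin--Salamon--Schwarz type \cite{pss}.
For generic data, evaluation at $\zeta$ is transverse to $\sigma(C)$ and to $\sigma(\partial C)$.
We have $\nu(\bar b)\geq-h-O(\delta)$.

The one-dimensional moduli spaces show that, modulo terms of nonnegative valuation, $d\bar b$ counts the solutions with $u(\zeta)\in\sigma(\partial C)$ and $E(u)<0$.
Apply {\sc(local)} to a set $\Sigma$ in the patch between the moving seam and the extra seam, chosen to contain both $\zeta$ and the moving segment.
Such a solution sends the moving segment outside $\on{supp}g$, so its $g$-term vanishes.
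Therefore
\begin{align}
\label{eq:db}
\nu(d\bar b)\geq-O(\delta).
\end{align}

\step{4}{We show that the inverse of $\bar c$ factors through $KB$, modulo terms of valuation at least $-O(\delta)$.}
Glue $S_\cap$ and $S_\cup$ to the inputs of a product quilt, along necks of a fixed length.
The two extra seams join up to form a circle, which bounds a disk $\Delta$ labeled $M$.
Denote the result by $S^\circ$.
If we erase the circle and label $\Delta$ by $Q$, we obtain a unit quilt $S$ whose last seam moves from $K$ to $K'$.

Choose regular data on $S$ that equal $(0,J_0)$ on $\Delta$ and on the band around $\partial\Delta$.
This is possible because we may still perturb on an open subset of every patch.
We may also assume that no rigid solution sends $\zeta$ to $\partial C$.
The rigid solutions on $S$ define a cycle $\bar c'$ for the pair $(K,K')$, with $\nu(\bar c')\geq-h-O(\delta)$.
Equip $S^\circ$ with the same data outside $\Delta$, and with $(0,J_0)$ on $\Delta$.

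We claim that there is an energy-preserving bijection
\begin{align}
\label{eq:bijection}
\left\{\begin{array}{c}\text{solutions on $S^\circ$ with}\\ u(\zeta)\in\sigma(C),\ E(u)<0\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{solutions on $S$ with}\\ u(\zeta)\in C,\ E(u)<0\end{array}\right\}.
\end{align}
Indeed, by {\sc(local)}, a solution on the left sends $\Delta$ into $U\times V$ and the outer half of the band into $U$.
Write its restriction to $\Delta$ as $(v_1,v_2)$.
By \eqref{eq:model}, $v_2$ is a holomorphic disk in $\bC^k$ with boundary on $\bR^k$, so it is constant.
The constraint at $\zeta$ forces $v_2=0$.
The map $v_1$ agrees along $\partial\Delta$ with the map on the adjacent patch, so the two fit together to form a solution on $S$.
Conversely, by {\sc(local)}, a solution on the right sends $\Delta$ into $U$, and we can set $v_2=0$.
The linearized problem on the left is the direct sum of the one on the right and the problem for $v_2$.
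The latter, with its point constraint, is invertible.
Hence \eqref{eq:bijection} preserves dimensions and regularity.

The right-hand side of \eqref{eq:bijection} omits the solutions on $S$ that have $E\geq0$ or $u(\zeta)\notin C$.
If $E<0$ and $u(\zeta)\notin C$, then the $g$-term vanishes by {\sc(local)}, so $E\geq-O(\delta)$.
The rigid elements of the left-hand side therefore count $\bar c'$, modulo terms of valuation at least $-O(\delta)$.

Now choose a generic path of data that starts with these data on $S^\circ$, deforms them to glued data, and then lets the two necks grow to infinity.
Define $\bar y$ by counting the rigid solutions over this path with $u(\zeta)\in\sigma(C)$ and $E(u)<0$.
Then $\nu(\bar y)\geq-h-O(\delta)$.
The corresponding one-dimensional moduli spaces have four kinds of ends and boundary points:
\begin{itemize}
\item the initial point of the path, which contributes the left-hand side of \eqref{eq:bijection};
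\item the infinite end of the path, which contributes $m(\bar b,\bar\eta)$;
\item breaking at the output, which contributes $d\bar y$;
\item solutions with $u(\zeta)\in\sigma(\partial C)$.
\end{itemize}
The set $\Sigma$ from Step 3 is present in every surface of the path, so solutions of the last kind have $E\geq-O(\delta)$.
In the second and third cases, the condition $E<0$ is imposed on the whole broken solution rather than on the component that contains $\zeta$.
The other components have $E\geq-O(\delta)$, so this changes the counts only by terms of valuation at least $-O(\delta)$.
We conclude that
\begin{align}
\label{eq:factor}
\nu\bigl(\bar c'+m(\bar b,\bar\eta)+d\bar y\bigr)\geq-O(\delta).
\end{align}

\step{5}{We prove {\sc(splitting)}.}
With $n$ as in Lemma~\ref{lem:R}, define
\begin{gather*}
c\coloneqq\iota\bar c,\qquad \eta\coloneqq\iota\bar\eta,\qquad \beta\coloneqq\iota\,d\bar b,\qquad y'\coloneqq\iota\bar y+n(\bar b,\bar\eta),
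\\
z\coloneqq\iota\bar c'+(\iota\bar b)\eta+Dy'.
\end{gather*}
Then $Dz=\beta\eta$.
By {\sc(product)},
\[
z=\iota\bigl(\bar c'+m(\bar b,\bar\eta)+d\bar y\bigr)+n(d\bar b,\bar\eta).
\]
It follows from \eqref{eq:db} and \eqref{eq:factor} that $\beta$ and $z$ have valuation at least $-O(\delta)$.

By gluing, $m(\bar c,\bar c')$ is homologous to the count on a unit quilt whose last seam moves from $K$ to $K'$ and back.
Replacing $\phi^{\psi(s)}$ by $\phi^{\lambda\psi(s)}$ for $\lambda\in[0,1]$ deforms this to a constant seam condition.
Throughout, the two $g$-terms contribute at least $-h$ to $E$.
By {\sc(product)}, we therefore have $c\,\iota\bar c'=1+Dy''$ with $\nu(y'')\geq-h-O(\delta)$.
Multiplying the definition of $z$ by $c$ gives
\[
cz=1+(c\,\iota\bar b)\eta+D(y''+cy').
\]
Take $b\coloneqq c\,\iota\bar b$ and $y\coloneqq y''+cy'$.
Both have valuation at least $-h-O(\delta)$, and $Db=c\beta$.

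\step{6}{We prove {\sc(divisible)}.}
Apply {\sc(product)} and gluing $N-1$ times.
This gives $c_1\cdots c_N=\iota\bar p+Dy$, where $\bar p$ counts the rigid solutions on a fixed unit quilt whose last seam has $N$ consecutive moving segments.
All the $g$-terms occur with the sign $+$, so $\nu(y)\geq-O(\delta)$.
Consider a solution that contributes to $\bar p$.
If $E_\geom\geq\eps_0$, then $E\geq h$.
Otherwise, apply {\sc(local)} to a set that contains all $N$ segments.
The $i$-th $g$-term is then within $\frac h{2N}$ of $h\gamma_i(x)$, for a point $x\in Q$ that does not depend on $i$.
Since $\sum_i\gamma_i=1$, the $g$-terms sum to at least $\frac h2$.
In both cases $E\geq\frac h2-O(\delta)$, so we can take $p\coloneqq\iota\bar p$.
\end{proof}

\subsection{The definition and properties of \texorpdfstring{$\cD(P,Y)$}{D(P,Y)}}
\label{ss:completed}

We regard an ungraded complex as a $\bZ$-graded complex by placing a copy of it in each degree.
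With this convention, the right dg modules over $\cF(P,Y)$ have a derived $\infty$-category, which is stable and presentable.
Denote by $\fm\subset\Lambda_0$ the maximal ideal.
Following \cite{gr}, we call a $\Lambda_0$-module \textbf{almost zero} if it is killed by $\fm$.

\begin{definition}
For a module $X$, denote by $X/q$ the cone of multiplication by $q$.
We call $X$ \textbf{negligible} if the cohomology of $(X/q)(K)$ is almost zero for every $K$.
Define $\cD(P,Y)$ to be the Verdier quotient of the derived $\infty$-category by the negligible modules.
\tri
\end{definition}

\begin{lemma}
\label{lem:D}
The $\infty$-category $\cD(P,Y)$ is stable and presentable, and the following hold.
\begin{itemize}
\item[(a)] Any correspondence $L$ from $M$ to $Q$ induces adjoint functors $L_!\dashv L^*$ between $\cD(P,M)$ and $\cD(P,Q)$. Both preserve colimits, and $L_!A\simeq AL$.
\item[(b)] $H\on{Hom}_{\cD(P,Y)}(K,K')\otimes_{\Lambda_0}\Lambda\cong HF(K,K';\Lambda)$.
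\item[(c)] $L^*K\simeq KL^t$.
\end{itemize}
\end{lemma}

\begin{proof}
The ideal $\fm$ is flat and satisfies $\fm^2=\fm$.
Thus $X$ is negligible if and only if $X\otimes^{\mathbb L}_{\Lambda_0}\fm/q\fm$ is acyclic.
The quotient is therefore a Bousfield localization, and it is stable and presentable.
The localization functor applies $W\mapsto\on{RHom}(\fm,W)^\wedge$ to each value of a module, where the hat denotes derived $q$-adic completion.

(a) Restriction and induction along $A\mapsto AL$ preserve colimits and commute with tensoring by $\fm/q\fm$.
They therefore preserve negligible modules, and the adjunction descends.
Induction sends the module represented by $A$ to the one represented by $AL$.

(b) The complex of morphisms is $\on{RHom}(\fm,R^{\geq0}(K,K'))^\wedge$.
Denote by $W\subset CF(\sff)$ the finitely generated free $\Lambda_0$-module of elements with $\nu\geq0$.
By {\sc(comparison)}, there are maps between $R^{\geq0}(K,K')$ and $W$ whose composites are homotopic to multiplication by a power of $q$.
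Any $\Lambda_0$-linear functor preserves this relation.
The map $W\to\on{RHom}(\fm,W)^\wedge$ has a cone with almost zero cohomology, so inverting $q$ gives the claim.

(c) Consider the surface $S_\cap$ with no marked point and no moving segment.
For data of size $O(\delta)$, applying $\iota$ to its count gives a cycle $\varepsilon_\delta\in R(KL^tL,K)$ with $\nu(\varepsilon_\delta)\geq-O(\delta)$.
This defines a map of modules
\[
R(A,KL^t)\to R(AL,K),\qquad f\mapsto\varepsilon_\delta\,(fL),
\]
where $fL$ denotes whiskering.
Glue the three quilts that define this map on Floer complexes.
In the result, every seam runs from the input to the output and every patch is a strip, so it is a quilted cylinder.
By Lemma~\ref{lem:R} and Rmk.~\ref{rmk:single}, our map is therefore a homotopy equivalence for each $A$, with inverse and homotopies that lose $O(\delta)$.

For $\delta'<\delta$, the same two results show that $\varepsilon_\delta+\varepsilon_{\delta'}$ has a primitive of valuation at least $-O(\delta)$.
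Take a sequence $\delta\to0$, and write $\fm$ as a sequential colimit of principal ideals.
These cycles and primitives define a map from the corresponding mapping telescope, which is $\fm\otimes KL^t$, to $L^*K$.
Its cone has almost zero cohomology.
So does the cone of $\fm\otimes KL^t\to KL^t$, and (c) follows.
\end{proof}

\begin{lemma}
\label{lem:conservative}
If $L$ covers $Q$, then $L^*\colon\cD(P,Q)\to\cD(P,M)$ is conservative.
\end{lemma}

\begin{proof}
Since these categories are stable, it suffices to show that if $L^*X'$ is negligible, then so is $X'$.
Set $X\coloneqq X'/q$.
The cohomology of $X(KB)=(L^*X)(KL^t)$ is almost zero for every $K$.
For a cycle $x$ in any value of $X$, define its \textbf{order} by
\[
o(x)\coloneqq\inf\{a\geq0\mid q^ax\text{ is exact}\}.
\]
Since $X$ is the cone of $q$, we have $o(x)\leq2$.
We must show $o(x)=0$.

Fix a cycle $x\in X(K)$, and apply Lemma~\ref{lem:split} with $4N\delta<\frac h2$.
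Multiply $c_i,\eta_i,\beta_i$ by $q^\delta$, multiply $z_i,b_i$ by $q^{2\delta}$, and multiply $y_i$ by $q^{3\delta}$.
Then $c_i,\eta_i,\beta_i,z_i$, $q^{2h}b_i$, and $q^{2h}y_i$ are morphisms in $\cF(P,Q)$, and
\[
Dz_i=\beta_i\eta_i,\qquad Db_i=c_i\beta_i,\qquad c_iz_i=q^{3\delta}+b_i\eta_i+Dy_i.
\]
Set $x_0\coloneqq x$ and $x_i\coloneqq x_{i-1}c_i\in X(K_i)$.

\step{1}{$o(x_{i-1})\leq\max(o(x_i),2h)+4\delta$.}
Fix $a>\max(o(x_i),2h)$, and write $q^ax_{i-1}c_i=dx'$.
Then
\[
d(x'z_i)=q^{a+3\delta}x_{i-1}+\xi\eta_i+d\bigl(x_{i-1}(q^ay_i)\bigr),
\qquad
\xi\coloneqq x_{i-1}(q^ab_i)+x'\beta_i.
\]
The element $\xi\in X(K_{i-1}B)$ is a cycle, because each of its two terms has differential $q^ax_{i-1}c_i\beta_i$.
Therefore $q^\delta\xi$ is exact, and so is $q^{a+4\delta}x_{i-1}$.

\step{2}{We prove the lemma.}
By {\sc(divisible)}, we have $c_1\cdots c_N=q^{h/2}p'+Dy'$, where $p'$ is a closed morphism in $\cF(P,Q)$ and $q^{2h}y'$ is a morphism in $\cF(P,Q)$.
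For $a\geq2h$, the cycle $q^ax_N$ is thus homologous to $q^{a+h/2}xp'$.
Hence $o(x_N)\leq\max(o(x)-\frac h2,2h)$.
Combining this with Step 1 gives
\[
o(x)\leq\max\bigl(o(x)-\tfrac h2,\,2h\bigr)+4N\delta.
\]
Since $o(x)$ is finite and $4N\delta<\frac h2$, we conclude that $o(x)<3h$.
We can take $h$ to be arbitrarily small, so $o(x)=0$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
The Barr--Beck--Lurie theorem (Thm.~4.7.3.5 of \cite{lurie}) implies that a functor between presentable $\infty$-categories is monadic if it has a left adjoint, is conservative, and preserves geometric realizations.
By Lemmas~\ref{lem:D}(a) and \ref{lem:conservative}, $L^*$ has these properties.
This proves {\sc(monadic)}.
Parts (a) and (c) of Lemma~\ref{lem:D} give {\sc(geometric)}.
These two statements identify $\on{Hom}_\sA(KL^t,K'L^t)$ with $\on{Hom}_{\cD(P,Q)}(K,K')$, so {\sc(reconstruction)} follows from Lemma~\ref{lem:D}(b).
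\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:quotient}]
Set $Q\coloneqq M\qu G$.
The level set $Z$ is compact and connected because $\Phi$ is proper.
It is a principal $G$-bundle over $Q$, so it is orientable, and it embeds in $M^-\times Q$ as a Lagrangian that submerses onto $Q$.
The classes $[\omega_Q]$ and $c_1(Q)$ are the restrictions to $Z$ of the two equivariant classes in the statement, so $Q$ is a manifold in our sense.

Consider a disk $(u,v)$ in $M^-\times Q$ with boundary on $Z$.
Since $Q$ is homotopy equivalent to the homotopy quotient $Z_G\subset M_G$, we can glue $u$ and $v$ to form a sphere in $M_G$.
The area and the Maslov index of $(u,v)$ are the values on this sphere of the equivariant symplectic class and of $2c_1^G(TM)$.
Thus $Z$ is a correspondence that covers $Q$, and Thm.~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} M.~Abouzaid, N.~Bottman, {\it Functoriality in categorical symplectic geometry}, arXiv:2210.11159.

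\bibitem{agv} M.~Abouzaid, Y.~Groman, U.~Varolgunes, {\it Framed $E_2$ structures in Floer theory}, Adv. Math. 450 (2024); and {\it Fukaya category with supports}, arXiv:2609.35565.

\bibitem{bcz} P.~Biran, O.~Cornea, J.~Zhang, {\it Triangulation, persistence, and Fukaya categories}, arXiv:2304.01785.

\bibitem{bv} J.~M.~Boardman, R.~M.~Vogt, {\it Homotopy invariant algebraic structures on topological spaces}, Lecture Notes in Math. 347, Springer, 1973.

\bibitem{b:realization} N.~Bottman, {\it Moduli spaces of witch curves topologically realize the 2-associahedra}, J. Symplectic Geom. 17 (2019), 1649--1682.

\bibitem{b:talk} N.~Bottman, {\it Functoriality in categorical symplectic geometry}, abstract of a talk at the Fields Institute.

\bibitem{bw} N.~Bottman, K.~Wehrheim, {\it Foundations of $(A_\infty,2)$-categories: from flow to linear}, arXiv:2412.18993.

\bibitem{cho} C.-H.~Cho, {\it Holomorphic discs, spin structures, and Floer cohomology of the Clifford torus}, Int. Math. Res. Not. (2004), 1803--1843.

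\bibitem{chll} D.~Choa, J.~Hu, S.-C.~Lau, Y.-L.~L.~Li, {\it Equivariant partially wrapped Fukaya categories on Liouville sectors}, arXiv:2512.24382.

\bibitem{el} J.~D.~Evans, Y.~Lekili, {\it Generating the Fukaya categories of Hamiltonian $G$-manifolds}, J. Amer. Math. Soc. 32 (2019), 119--162.

\bibitem{fhs} A.~Floer, H.~Hofer, D.~Salamon, {\it Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995), 251--292.

\bibitem{fukaya} K.~Fukaya, {\it Unobstructed immersed Lagrangian correspondence and filtered $A_\infty$ functor}, SIGMA 21 (2025).

\bibitem{gr} O.~Gabber, L.~Ramero, {\it Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem{gotay} M.~J.~Gotay, {\it On coisotropic imbeddings of presymplectic manifolds}, Proc. Amer. Math. Soc. 84 (1982), 111--114.

\bibitem{lurie} J.~Lurie, {\it Higher algebra}, 2017.

\bibitem{mathew} A.~Mathew, {\it The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016), 403--541.

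\bibitem{mau} S.~Ma'u, {\it Gluing pseudoholomorphic quilted disks}, arXiv:0909.3339.

\bibitem{mww} S.~Ma'u, K.~Wehrheim, C.~Woodward, {\it $A_\infty$ functors for Lagrangian correspondences}, Selecta Math. 24 (2018), 1913--2002.

\bibitem{oh} Y.-G.~Oh, {\it Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. 46 (1993), 949--993; addendum, 48 (1995), 1299--1302.

\bibitem{oh:book} Y.-G.~Oh, {\it Symplectic topology and Floer homology}, vol.~2, Cambridge University Press, 2015.

\bibitem{perutz} T.~Perutz, {\it A symplectic Gysin sequence}, arXiv:0807.1863.

\bibitem{pss} S.~Piunikhin, D.~Salamon, M.~Schwarz, {\it Symplectic Floer--Donaldson theory and quantum cohomology}, in: Contact and symplectic geometry, Cambridge University Press, 1996, 171--200.

\bibitem{pt} D.~Pomerleano, C.~Teleman, {\it Quantization commutes with reduction again: the quantum GIT conjecture I}, arXiv:2405.20301.

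\bibitem{seidel} P.~Seidel, {\it Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{smale} S.~Smale, {\it Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

\bibitem{tamarkin} D.~Tamarkin, {\it Microlocal category}, arXiv:1511.08961.

\bibitem{teleman} C.~Teleman, {\it Gauge theory and mirror symmetry}, Proceedings of the ICM, Seoul, 2014.

\bibitem{ww:func} K.~Wehrheim, C.~Woodward, {\it Functoriality for Lagrangian correspondences in Floer theory}, Quantum Topol. 1 (2010), 129--170.

\bibitem{ww:quilts} K.~Wehrheim, C.~Woodward, {\it Pseudoholomorphic quilts}, J. Symplectic Geom. 13 (2015), 849--904.

\end{thebibliography}

\end{document}
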